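\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cY{{\mathcal Y}}
\def\bQ{{\mathbb Q}}
\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\bN{{\mathbb N}}
\def\bP{{\mathbb P}}
\let\ol=\overline
\let\ep=\varepsilon

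\begin{document}

\title[Positive slopes and rational curves of bounded degree]{Foliations with positive slopes\\ and rational curves of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cF$ be a foliation of rank $r$ on a complex projective manifold, whose minimal slope $\mu$ with respect to a movable class $\alpha$ is positive. By a theorem of Campana and P\u aun, its general leaf is algebraic and rationally connected. We make this theorem effective. For any nef divisor $L$, two general points of a general leaf lie on an irreducible rational curve of degree at most $C(r)\,L\cdot\alpha/\mu$, where $C(r)$ depends on the rank only. Up to the factor $C(r)$, this computes the least degree of such a curve. The factor cannot be chosen independently of $r$, whereas for chains of rational curves its optimal value is $2$. We also obtain a sharp bound for the degree of the leaves.
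\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The purpose of this article is to measure the rational curves which are produced by the positivity of a foliation. We show that the least degree of a rational curve joining two general points of a leaf is determined by slopes, up to a factor which depends only on the rank.

Let $X$ be a complex projective manifold, let $\cF\subset T_X$ be a foliation of rank $r$, and let $\alpha$ be a movable class on $X$. We denote by
$$\mu_1\geq\dots\geq\mu_r=\mu_{\alpha,\min}(\cF)$$
the Harder--Narasimhan slopes of $\cF$ with respect to $\alpha$, repeated according to the ranks. The starting point is \cite[Theorem 1.1]{CP}: \emph{if $\mu_{\alpha,\min}(\cF)>0$, then on some modification of $X$ the foliation is defined by a fibration whose general fibre $F$ is rationally connected.} We call $F$ the \emph{general leaf} of $\cF$.

As a qualitative statement this cannot be improved, since its converse holds on a suitable birational model \cite{Ca}. It has been extended to compact K\"ahler manifolds \cite{Ou, CaP}, and there are versions for orbifolds and stacks \cite{Ca, CMZ}. These results give no bound for the degree of the connecting curves. Our main result provides one.

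\begin{theorem}\label{main}
For every $r\geq1$ there is a constant $C(r)$ with the following property. Let $\cF$ be a foliation of rank $r$ on a projective manifold $X$, such that $\mu_{\alpha,\min}(\cF)>0$ for a movable class $\alpha$. Let $L$ be a nef $\bQ$-divisor on $X$. Then the general leaf of $\cF$ contains a very free rational curve $\Gamma$ such that
\begin{equation}\label{mainineq}
L\cdot\Gamma\leq C(r)\,\frac{L\cdot\alpha}{\mu_{\alpha,\min}(\cF)}.
\end{equation}
In particular, two general points of the general leaf lie on an irreducible rational curve satisfying \eqref{mainineq}.
\end{theorem}

The constant does not depend on $X$, on its dimension, on the singularities of $\cF$, or on the denominators of $L$. Conversely, the class $\alpha$ of a very free curve in the general leaf satisfies $\mu_{\alpha,\min}(\cF)\geq 1$. Thus \eqref{mainineq} is optimal up to the factor $C(r)$ for every triple $(X,\cF,L)$, see Corollary \ref{twosided}.

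The bounds previously known for foliations concern a rational curve through \emph{one} point. They go back to Miyaoka and Shepherd-Barron, see \cite{BM, KST}, and their optimal constant $r+1$ was found recently, in \cite{JLR} for $\cF=T_X$ and in the work reported in \cite[\S3.1]{Liu} for foliations. Such a curve need not leave the leaves of a smaller foliation. For two points, bounds are classical on Fano manifolds \cite{KMM}. To our knowledge, Theorem \ref{main} is new already for $\cF=T_X$.
\smallskip

One would like to have \eqref{mainineq} with an absolute constant. If chains of rational curves are allowed, this is possible. The algebraicity of the leaves also has a sharp effective form.

\begin{theorem}\label{sharp}
Under the hypotheses of Theorem \ref{main}, the general leaf $F$ has the following properties.
\begin{enumerate}
\item[(1)] $\displaystyle L^r\cdot F\leq\Big(1+\frac1r\Big)^r\,\frac{(L\cdot\alpha)^r}{\mu_1\cdots\mu_r}$.
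\smallskip
\item[(2)] Any two points of $F$ lie on a connected union of rational curves of $F$, of total $L$-degree at most $2\,L\cdot\alpha/\mu_{\alpha,\min}(\cF)$.
\end{enumerate}
Both constants are optimal for every $r$.
\end{theorem}

The proof of (1) uses jets along the leaves, as in \cite{BM, CP}. For Fano manifolds with semistable tangent bundle, filtrations by jets were used to bound the volume by Ran--Clemens \cite{RC} and, with the sharp constant, by Lyu--Zhang \cite{LZ}.

For irreducible curves there is no absolute constant.

\begin{theorem}\label{lower}
For infinitely many $r$ there are a toric projective manifold $X$ of dimension $r$, a nef $\bQ$-divisor $L$ and a movable class $\alpha$ with $L\cdot\alpha>0$ and $\mu_{\alpha,\min}(T_X)\geq1$, such that every irreducible curve $\Gamma$ through two very general points satisfies
$$L\cdot\Gamma\geq\tfrac13\, r^{1/6}\,L\cdot\alpha.$$
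In particular, $C(r)\geq r^{1/6}/3$ for these values of $r$.
\end{theorem}

We do not determine the growth of $C(r)$. Our upper bound is not explicit, since it relies on theorems of Birkar \cite{B1, B2} and on Noetherian induction. We treat projective manifolds only.
\smallskip

Theorem \ref{lower} shows that one cannot simply smooth the chains of Theorem \ref{sharp}, and the proof of Theorem \ref{main} follows a different route. The minimal model program presents the leaf as a tower of Fano fibrations, whose fibres are bounded, but whose sizes with respect to $L$ may be very different. We lift a very free curve through this tower, one step at a time. The main point is that each lifting has a cost which is \emph{linear} in the degree of the discriminant and moduli divisors of the canonical bundle formula. These divisors are in turn controlled by $\alpha$. Towers of this kind are also used in \cite{B2}, to prove the boundedness of rationally connected Calabi--Yau pairs.
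\medskip

\noindent\emph{Structure of the text.}

Section 2 contains an approximate restriction theorem for movable classes. It reduces the problem to a fibration over a curve, having a section with ample normal bundle.

Section 3 proves Theorem \ref{sharp}, which is not used in the proof of Theorem \ref{main}.

Sections 4 and 5 construct sections of linearly bounded degree, first for rationally connected fibrations with bounded fibres, and then for Fano fibrations with a boundary.

Section 6 proves Theorem \ref{main}, and Section 7 proves Theorem \ref{lower}. Section 8 gives applications to cotangent tensors and to singular Fano varieties.

\section{Movable classes and restriction to curves}

\subsection{Conventions}\label{conv}

A \emph{fibration} is a surjective morphism with connected fibres between normal projective varieties. A \emph{modification} $\pi:X'\to X$ is a birational morphism of projective manifolds. A class $\alpha\in N_1(X)_\bR$ is movable if it is non-negative on effective divisors. Its inverse image, defined by $\pi^*\alpha\cdot D=\alpha\cdot\pi_*D$, is again movable.

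We refer to \cite[\S2]{CP} and \cite{GKP} for slopes with respect to movable classes. Harder--Narasimhan filtrations exist, and reflexive tensor products and symmetric powers of semistable sheaves are semistable. A subsheaf of rank $k$ has degree at most the sum of the $k$ largest slopes. Since $\pi^*\alpha$ vanishes on exceptional divisors, the foliation induced by $\cF$ on $X'$ has the same slopes with respect to $\pi^*\alpha$ as $\cF$ has with respect to $\alpha$.

A curve $\Gamma:\bP^1\to X$ is \emph{very free} if $\Gamma^*T_X$ is ample. We use the following facts, see \cite[II.3 and IV.3]{Ko}. The class of such a curve is movable, and $K_X\cdot\Gamma<0$. Its general deformation avoids any given subset of codimension two. It deforms to the nearby fibres of a smooth family. A rational curve through two very general points is very free. Hence, after a general deformation, very free curves can be transported by birational maps.

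In proving Theorems \ref{main} and \ref{sharp}, we may therefore assume that $\cF=\ker(df)$ for a fibration $f:X\to Z$ between manifolds, with rationally connected general fibre. We may also assume that $L$ is ample. Indeed, we can replace $L$ by $L+tA$ with $A$ ample and let $t\to0$, because the $L$-degrees of curves form a discrete set. For the same reason, it suffices to prove the statements on curves with $L\cdot\alpha/\mu_{\alpha,\min}(\cF)$ replaced by an arbitrary larger number $c$.

\subsection{An approximate restriction theorem}

The theorem of Mehta--Ramanathan does not apply to movable classes, but the following substitute is enough for us. The variational argument is inspired by \cite{BDPP} and \cite{LX}.

\begin{lemma}\label{restr}
Let $X$ be a projective manifold of dimension $n$, let $\cE\neq0$ be a torsion-free sheaf, $L$ a nef $\bQ$-divisor, $\alpha$ a movable class and $\eta>0$. There are a modification $\pi:X'\to X$, an ample divisor $H$ on $X'$ and a positive multiple $\gamma$ of $H^{n-1}$ such that
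$$\pi^*L\cdot\gamma\leq L\cdot\alpha+\eta,\qquad \mu_{\gamma,\min}(\pi^*\cE/{\rm torsion})\geq\mu_{\alpha,\min}(\cE)-\eta.$$
\end{lemma}

\begin{proof}
The minimal slope is a superadditive function of the class. After a small perturbation, we may thus assume that $\alpha$ is positive on all non-zero pseudo-effective classes. Fix an ample divisor $A$ such that $\cE(A)$ is globally generated and $a:=\mu_{\alpha,\min}(\cE(A))>0$. Put
$$V:=\sup\frac{H^n}{(\pi_*H\cdot\alpha)^n},$$
where $\pi:X'\to X$ is any modification and $H$ is ample on $X'$. This is finite, since $H^n\leq\vol(\pi_*H)$ and the pseudo-effective classes of $\alpha$-degree one form a compact set. By Fujita approximation, every $\bR$-divisor $D$ on every modification satisfies
\begin{equation}\label{volV}
\vol(D)\leq V\max(0,\pi_*D\cdot\alpha)^n.
\end{equation}
Let $t>0$ be small. Choose a real multiple $H$ of an ample divisor on some $X'$ such that $\pi_*H\cdot\alpha=1$ and $H^n\geq V-t^2$, and put $\gamma:=H^{n-1}/V$. We omit inverse images of divisors from the notation. The error terms below are independent of $X'$ and $H$.

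If $M$ is $L$ or $A$, then \eqref{volV} gives
$$H^n+nt\,H^{n-1}\cdot M\leq(H+tM)^n\leq V(1+t\,M\cdot\alpha)^n,$$
so that $M\cdot\gamma\leq M\cdot\alpha+O(t)$.

Let $\cQ'$ be a torsion-free quotient of $\pi^*\cE(A)$ of rank $q>0$, and let $\cQ$ be the corresponding quotient of $\cE(A)$. The bundle $\det\cQ'$ is globally generated in codimension one. Resolving its base locus, we get a nef divisor $P$ on a further modification, whose direct images on $X'$ and $X$ are $c_1(\cQ')$ and $c_1(\cQ)$. We have $c_1(\cQ)\cdot\alpha\geq qa$. Siu's inequality \cite[Theorem 2.2.15]{Laz} and \eqref{volV} now give
$$H^n-nt\,H^{n-1}\cdot P\leq\vol(H-tP)\leq V(1-tqa)^n.$$
Hence $c_1(\cQ')\cdot\gamma=P\cdot\gamma\geq qa-O(t)$, uniformly in $\cQ'$. Twisting back by $-A$ and taking $t$ small finishes the proof.
\end{proof}

\subsection{Reduction to a fibration over a curve}

If $s$ is a section of a fibration $W\to B$ from a manifold to a curve, then the fibration is smooth along $s$. The normal bundle $N_s$ is the restriction of the relative tangent bundle.

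\begin{lemma}\label{lift}
Let $h:Y\to T$ be a surjective morphism of projective varieties, smooth with connected fibres over a dense open set $T^\circ$. Let $B$ be a smooth projective curve and $\sigma:B\to Y$ a morphism such that $h\sigma(B)$ meets $T^\circ$. Then the component of $Y\times_TB$ dominating $B$ has a resolution $W$, which is an isomorphism over $T^\circ$, with the following property. If $s$ is the section of $W\to B$ induced by $\sigma$, there is a map
$$\sigma^*\Der(Y/T)\to N_s$$
which is an isomorphism at the generic point of $B$.
\end{lemma}

\begin{proof}
A local $\cO_T$-linear derivation of $\cO_Y$ induces an $\cO_B$-linear derivation on $Y\times_TB$. In characteristic zero it preserves the reduced components. It extends to the normalization by Seidenberg's theorem, and then to the functorial resolution $W$ by \cite[Corollary 4.7]{GKK}. It remains to restrict it to $s$.
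\end{proof}

\begin{proposition}\label{reduction}
Let $f:X\to Z$, $\cF$ and $\alpha$ be as in \S\ref{conv}, with $L$ ample, and let $c>L\cdot\alpha/\mu_{\alpha,\min}(\cF)$. Let $Z^\circ\subset Z$ be a dense open set over which $f$ is smooth. There are a fibration $W\to B$ from a projective manifold to a curve, an ample $\bQ$-divisor $L_W$, and a section $s$, such that:
\begin{enumerate}
\item[(i)] the general fibres of $(W,L_W)$ are fibres of $(X,L)$ over points of $Z^\circ$;
\item[(ii)] $\mu_{\min}(N_s)>0$ and $L_W\cdot s<c\,\mu_{\min}(N_s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{restr} to $\cF$ with $\eta$ small, and put $\cG:=\pi^*\cF/{\rm torsion}$. Let $B\subset X'$ be a general complete intersection curve of large multiples of $H$. By the theorem of Mehta--Ramanathan, $\cG|_B$ is a vector bundle with $L\cdot B<c\,\mu_{\min}(\cG|_B)$.

Since $\cF=\Der(X/Z)$, Lemma \ref{lift} gives $W$, $s$ and a generic isomorphism $\cG|_B\to N_s$. Hence $\mu_{\min}(N_s)\geq\mu_{\min}(\cG|_B)$. Finally, the inverse image of $L$ on $W$ becomes ample after adding an arbitrarily small $\bQ$-divisor supported in fibres of $W\to B$.
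\end{proof}

\section{The degree of the leaves and of connecting chains}

We prove here Theorem \ref{sharp}, in the setting of \S\ref{conv}.

\subsection{The degree of the leaves}

Let $k$ be large and divisible, and put $\cV:=H^0(X,kL)\otimes\cO_X$. The foliation is regular outside a set of codimension two. On the complement, Taylor expansion along the local leaves maps $\cV$ to the bundles of leafwise jets of $kL$. Let $\cV_j\subset\cV$ be the saturated subsheaf of elements vanishing to order at least $j$. The leading term gives an injection
$$\cV_j/\cV_{j+1}\to(\Sym^j\cF^*)^{**}\otimes\cO_X(kL).$$
The filtration stabilizes at a subsheaf $\cV_\infty$. The quotient $\cQ:=\cV/\cV_\infty$ has rank $h:=h^0(F,kL)$ and is globally generated, so that $c_1(\cQ)\cdot\alpha\geq0$.

The slopes of $(\Sym^j\cF^*)^{**}$ are the numbers $-\sum a_i\mu_i$, where $a\in\bN^r$ and $\sum a_i=j$. Let $S(h)$ be the sum of the $h$ smallest values of $\sum a_i\mu_i$ on $\bN^r$, counted with multiplicity. Adding the degrees of the graded pieces of $\cQ$, we get
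$$0\leq c_1(\cQ)\cdot\alpha\leq hk\,L\cdot\alpha-S(h).$$
The number of $a\in\bN^r$ with $\sum a_i\mu_i\leq x$ is asymptotic to $x^r/(r!\,\mu_1\cdots\mu_r)$. Therefore
$$S(h)\sim\frac r{r+1}\,h\,(r!\,h\,\mu_1\cdots\mu_r)^{1/r}.$$
Since $r!\,h\sim k^r\,L^r\cdot F$, letting $k\to\infty$ proves (1). Equality holds for $\cF=T_{\bP^r}$, with $L$ a hyperplane and $\alpha$ a line.\qed

\subsection{Connecting chains}

We use a two-point form of Mori's bend-and-break. For a fibration with polarization and $c>0$, consider the pairs of points lying in a common smooth fibre. Call such a pair \emph{close} if the points are equal, or if they lie on the image of a genus zero stable map to that fibre, of degree at most $2c$. This is a closed condition. If some pair for $f$ were not close, then all fibres over a dense open set $Z^\circ$ would contain such a pair. By Proposition \ref{reduction}, it thus suffices to prove the next lemma.

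\begin{lemma}
Let $W\to B$, $L_W$, $s$ and $c$ be as in Proposition \ref{reduction}. Then all pairs of points in a smooth fibre of $W\to B$ are close.
\end{lemma}

\begin{proof}
Assume the contrary, and reduce modulo a large prime $p$. The pairs which are not close still form a dense open set, which dominates $B$. By \cite[Corollary 2.5]{La}, there is a number $\mu'=\mu_{\min}(N_s)-O(1/p)$ such that, for all $e$, the inverse image of $N_s$ by the $e$-th Frobenius map has minimal slope at least $p^e\mu'$. We take $p$ so large that $L_W\cdot s<c\mu'$.

Let $W_e\to B$ be the base change by this Frobenius map, and let $s_e$ be the induced section, of degree $p^eL_W\cdot s$. Let $g$ be the genus of $B$, and let $q$ be the largest integer such that $2q<p^e\mu'-(2g-2)$. For distinct points $b_1,\dots,b_{2q}\in B$ we have
$$H^1\big(B,N_{s_e}(-b_1-\dots-b_{2q})\big)=0.$$
Hence a deformation of $s_e$ passes through $2q$ general points of the fibres over the $b_i$. By specialization, \emph{any} $2q$ points in smooth fibres of $W_e$ lie on the image of a stable map of genus $g$, of degree one over $B$ and of $L_W$-degree $p^eL_W\cdot s$. Such a map consists of a section and of vertical trees of rational curves, with at most one tree in each fibre.

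We apply this to $q$ pairs which are not close and lie in distinct fibres. Each pair lies on a tree of degree greater than $2c$, so $2cq<p^eL_W\cdot s$. Letting $e\to\infty$ gives $c\mu'\leq L_W\cdot s$, a contradiction.
\end{proof}

This proves (2). For the optimality, take $\cF=T_X$ on $X=(\bP^1)^r$, with $L$ and $\alpha$ of multidegree $(1,\dots,1)$. Then $2L\cdot\alpha/\mu_{\alpha,\min}(\cF)=r$, and a connected curve through two general points has degree at least $r$.\qed

\section{Sections of rationally connected fibrations}

A rationally connected fibration over a curve has a section by \cite{GHS}, and a section with ample normal bundle by the smoothing of combs \cite[IV.6]{Ko}. We need a version of these results with a linear bound.

\begin{proposition}\label{ghs}
For all $r,d\geq1$ there is a constant $C$ with the following property. Let $S$ be a projective manifold of dimension $r+1$, and let $S\to\bP^1$ be a fibration with rationally connected general fibre $G$. Let $M$ be a base point free divisor such that $|M|$ maps $G$ birationally onto its image, and $M^r\cdot G\leq d$. Then there is a section $\sigma$ with ample normal bundle such that
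$$M\cdot\sigma\leq C\,(1+M^{r+1}).$$
\end{proposition}

\begin{proof}
We may assume that $M^r\cdot G=d$, and we put $h:=M^{r+1}$. Any $r+2$ general sections of $M$ map $S$ birationally onto a hypersurface of bidegree $(h,d)$ in $\bP^1\times\bP^{r+1}$. Its equation defines a morphism $\psi:\bP^1\to|\cO_{\bP^{r+1}}(d)|$ of degree $h$.

By Noetherian induction, the set of integral hypersurfaces of degree $d$ is a finite union of smooth irreducible locally closed subsets $T$, each equipped with the following data:
\begin{enumerate}
\item[(i)] a smooth projective morphism $\cY\to T$, and a map $\cY\to\bP^{r+1}$ which resolves the corresponding hypersurface on each fibre;
\item[(ii)] a finite linear projection $u:\ol T\to\bP^e$ and an open set $U\subset\bP^e$, such that $T=u^{-1}(U)$ is \'etale over $U$.
\end{enumerate}
For each $T$ we fix a projective compactification $\ol\cY\to\ol T\times\bP^{r+1}$ of $\cY$, and an ample divisor $A$ on $\ol\cY$. The constants implied by the symbol $\lesssim$ depend only on these finitely many data, hence only on $r$ and $d$.

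Let $T$ be a stratum containing $\psi(t)$ for general $t$. All fibres of $\cY\to T$ are rationally connected, by deformation invariance.
\smallskip

\noindent\emph{Step 1. The map $\psi$ has a lift $\sigma_0:\bP^1\to\ol\cY$ with $A\cdot\sigma_0\lesssim h$.}

If $h=0$ we take a constant lift, so assume that $h>0$. Let $\cR\to U$ be the Weil restriction of $\cY\to T$ along $T\to U$. It is smooth and projective, and its fibres are products of fibres of $\cY$. Fix a smooth projective compactification $\ol\cR\to\bP^e$ and an ample divisor $A'$ on it. The inverse image of a general line $\ell$ is smooth, so it has a section $\lambda:\ell\to\ol\cR$ with ample normal bundle. We fix one such $\lambda$. The map $\ol\cR\to\bP^e$ is smooth along $\lambda$.

Let $\nu:\bP^1\to\ell$ be a map of degree $h$. Since $H^1\big((\lambda\nu)^*T_{\ol\cR/\bP^e}\big)=0$, the morphism
$$\Hom(\bP^1,\ol\cR)\to\Hom(\bP^1,\bP^e)$$
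is smooth at $\lambda\nu$. The space of maps $\bP^1\to\bP^e$ of degree $h$ is irreducible. Its general member therefore has a lift of $A'$-degree $h\,A'\cdot\lambda$. We specialize the graphs of these lifts, and keep the component of degree one over $\bP^1$. This gives a lift $\lambda'$ of $u\psi$ with $A'\cdot\lambda'\leq h\,A'\cdot\lambda$.

The curve $(\lambda',\psi)$ in $\ol\cR\times_{\bP^e}\ol T$ meets the open set $\cR\times_UT$, on which the tautological morphism to $\cY$ is defined. Let $\sigma_0$ be its image. Near each point of this open set, the tautological morphism is given by forms of bounded degree which do not all vanish at that point. Hence $A\cdot\sigma_0\lesssim h$.
\smallskip

\noindent\emph{Step 2. Making the normal bundle ample.}

Apply Lemma \ref{lift} to $\sigma_0$. We get a manifold $S_1\to\bP^1$, birational to $S$ over $\bP^1$, with a section still denoted by $\sigma_0$. Fix an integer $a$ such that $\Der(\ol\cY/\ol T)(aA)$ is globally generated. Then
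$$N_{\sigma_0}=\bigoplus_{i=1}^r\cO(a_i),\qquad a_i\geq-b,\quad\hbox{where } b:=a\,A\cdot\sigma_0\lesssim h.$$

In a fibre of $\cY\to T$, there is an unramified very free curve through any point with any given tangent direction, see \cite[\S2]{De}. The $A$-degree of this curve can be bounded uniformly. Indeed, for a very free curve $\Gamma$ in a fibre we have $H^1(\Gamma^*T_{\cY/T}(-2))=0$. The directions obtained in a given degree thus form an open subset of the projectivized relative tangent bundle, which is quasi-compact.

For each $i$, attach to $\sigma_0$ a number $b+2$ of such curves, tangent to the direction of the summand $\cO(a_i)$. We place all of them in distinct fibres over $\psi^{-1}(T)$. The resulting comb is unramified in $S_1$. By \cite[Lemma 2.6]{GHS}, its normal bundle $N$ restricts to $\bigoplus\cO(a_i+b+2)$ on $\sigma_0$, and it is globally generated on each tooth. Thus $N$ is globally generated, and $H^1(N(-x-y))=0$ for two general points $x,y$ of $\sigma_0$. The comb therefore deforms to a section $\sigma$ with ample normal bundle, and
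$$A\cdot\sigma\lesssim A\cdot\sigma_0+r(b+2)\lesssim1+h.$$
The image of $\sigma$ in $\bP^{r+1}$ has degree $\lesssim1+h$ as well. A section over $\bP^1$ is very free if and only if its normal bundle is ample. Hence a general deformation of $\sigma$ gives the required section of $S$.
\end{proof}

\section{Fano fibrations over the projective line}

\subsection{Pairs and their transforms}

Let $0<\ep\leq1/2$ be a rational number.

\begin{defn}
An $\ep$-pair $(V,\Delta)$ consists of a projective manifold and of an effective $\bQ$-divisor with simple normal crossing support and coefficients at most $1-\ep$. If $\pi:V'\to V$ is a log resolution with reduced exceptional divisor $E$, the transform of $\Delta$ is $\Delta':=\pi_*^{-1}\Delta+(1-\ep)E$.
\end{defn}

An $\ep$-pair is $\ep$-lc, and its transform is an $\ep$-pair. If $\Delta$ is big then so is $\Delta'$, which dominates a small multiple of $\pi^*\Delta$.

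\begin{lemma}\label{transform}
For $0\leq t\leq1+\ep$, the divisor $K_{V'}+t\Delta'-\pi^*(K_V+t\Delta)$ is effective and exceptional. If $\Gamma'$ is a very free curve on $V'$ with image $\Gamma$ in $V$, then
\begin{equation}\label{descent}
\ep\,\Delta\cdot\Gamma\leq2\,\Delta'\cdot\Gamma'-(K_V+\Delta)\cdot\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
The first claim is clear for $t=0$. For $t=1+\ep$, the pair $(V,t\Delta)$ is $\ep^2$-lc and $E$ has coefficient $1-\ep^2$ in $t\Delta'$. The other values follow by linearity. Since $K_{V'}\cdot\Gamma'<0$, we deduce that $(K_V+(1+\ep)\Delta)\cdot\Gamma\leq(1+\ep)\Delta'\cdot\Gamma'$, which gives \eqref{descent}.
\end{proof}

We shall use the following form of Birkar's boundedness theorems.

\begin{theorem}[{\cite[Theorems 1.1 and 1.8]{B1}}]\label{bab}
Given $r$ and $\ep$, there are integers $m\geq2$ and $d$, and a rational number $0<\tau<1$, with the following property. Let $(G,\Theta)$ be a projective $\ep$-lc pair of dimension $r$, with $\Theta$ ample and $K_G+\Theta\sim_\bQ0$. Then $-mK_G$ is very ample, $(-mK_G)^r\leq d$, and $(G,\Theta+\tau D)$ is klt for every effective $D\sim_\bQ-K_G$.
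\end{theorem}

\subsection{Sections of linearly bounded degree}

The main result of this section bounds the degree of a section with respect to the whole boundary, exceptional components included.

\begin{proposition}\label{key}
For all $r\geq1$ and $\ep$ there is a constant $C$ with the following property. Let $(S,\Delta)$ be an $\ep$-pair of dimension $r+1$. Let $\nu:S\to T$ be a birational morphism onto a normal projective variety, and let $T\to\bP^1$ be a fibration with general fibre $G$. Put $\Theta:=\nu_*\Delta$, and assume that:
\begin{enumerate}
\item[(i)] $\Theta$ is $\bQ$-Cartier and ample over $\bP^1$;
\item[(ii)] $K_{T/\bP^1}+\Theta\sim_\bQ\theta G$ for some $\theta\geq0$;
\item[(iii)] $K_S+\Delta\geq\nu^*(K_T+\Theta)$.
\end{enumerate}
Then $S\to\bP^1$ has a section $\sigma$ with ample normal bundle such that
$$\Delta\cdot\sigma\leq C\,(1+\theta).$$
\end{proposition}

By (iii) the pair $(T,\Theta)$ is $\ep$-lc. So Theorem \ref{bab} applies to $(G,\Theta|_G)$, and $G$ is rationally connected by \cite{Zh}. We keep the notation $m,d,\tau$, and write $K:=K_{T/\bP^1}$. The divisor $mK$ is Cartier near $G$. We also denote by $G$ the class of a fibre on any model of $T$. In this section, the constants implied by $\lesssim$ depend only on $r$ and $\ep$.

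The proof rests on two estimates, and both follow from the next standard lemma.

\begin{lemma}\label{extend}
Let $A$ be an integral $\bQ$-Cartier divisor on $T$, Cartier near $G$. Let $\Xi$ be an effective $\bQ$-Cartier divisor such that $(G,\Xi|_G)$ is klt. Assume that, on some resolution $\pi:T'\to T$, there is an effective $\bQ$-divisor $E$ supported in fibres such that $\pi^*(A+G-K-\Xi)-E$ is nef and big. Then $H^0(T,A)\to H^0(G,A|_G)$ is surjective.
\end{lemma}

\begin{proof}
We may assume that all the divisors involved have simple normal crossings on $T'$. Put $A':=K_{T'}+\lceil\pi^*(A-K_T-\Xi)-E\rceil$. Since $K_T\sim K-2G$, the Kawamata--Viehweg theorem gives $H^1(T',A'-G)=0$. We have $\pi_*A'\leq A$. Near the general fibre, $A'-\pi^*A$ is effective and exceptional, by the klt assumption. The lemma follows.
\end{proof}

The first estimate is a variant of Jiang's argument for the volume of Fano fibrations \cite{Ji}.

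\begin{lemma}\label{volume}
For all rational $x>0$ and $y\geq0$, we have
$$\vol(x\Theta+yG)\leq(r+1)\,x^r(-K_G)^r\,(y+x\theta/\tau).$$
\end{lemma}

\begin{proof}
Assume that $\Theta-tG\sim_\bQ D\geq0$, with $\tau t>\theta$. For $\eta>0$ small, put $A:=-G$ and $\Xi:=(1-\tau-\eta)\Theta+\tau D$. The pair $(G,\Xi|_G)$ is klt, and
$$A+G-K-\Xi\sim_\bQ\eta\Theta+(\tau t-\theta)G$$
is ample. By Lemma \ref{extend}, $-G$ has a non-zero section, which is absurd.

Hence, for $k$ divisible, a non-zero section of $k(x\Theta+yG)$ vanishes along $G$ to order at most $k(y+x\theta/\tau)$. Each step of the filtration by this order has dimension at most $h^0(G,kx\Theta|_G)$. We conclude by letting $k\to\infty$.
\end{proof}

The second estimate uses the minimal twist argument of Viehweg and Popa--Schnell \cite{PS}.

\begin{lemma}\label{twist}
Let $b$ be the least integer such that the restriction map $H^0(T,-mK+bG)\to H^0(G,-mK_G)$ is surjective. Then $b\leq m(1+\tau)\theta/\tau$.
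\end{lemma}

\begin{proof}
The integer $b$ exists, since the direct image of $\cO_T(-mK)$ on $\bP^1$ is a non-zero vector bundle. The system $|-mK+bG|$ embeds $G$. On a resolution, its inverse image is therefore the sum of a free divisor $M$, big on the general fibre, and of an effective $\bQ$-divisor supported in fibres.

Put $A:=-mK+(b-1)G$ and $\Xi:=(1+\tau)\Theta$. The pair $(G,\Xi|_G)$ is klt, and
$$A+G-K-\Xi\sim_\bQ\Big(1-\frac\tau m\Big)(-mK+bG)+\Big(\frac{\tau b}m-(1+\tau)\theta\Big)G.$$
If the last coefficient were positive, Lemma \ref{extend} would apply, and contradict the minimality of $b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Choose $r+1$ general sections of $-mK+bG$. They define a finite morphism $G\to\bP^r$. Let $S'\to S$ be a log resolution which resolves both this linear system and $|-mK+bG|$. Denote their free parts by $M_1$ and $M$ respectively, so that $M-M_1$ is effective. Let $\Delta'$ be the transform of $\Delta$. We obtain a generically finite morphism
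$$\rho:S'\to P:=\bP^1\times\bP^r,\qquad H:=\rho^*\cO(1,1)=G+M_1.$$
By Lemma \ref{twist}, the direct images on $T$ of $M$ and of $H$ are bounded above, up to $\bQ$-linear equivalence, by $m\Theta+yG$ with $0\leq y\lesssim1+\theta$. Volumes do not decrease under birational direct image. So $M^{r+1}\lesssim1+\theta$ by Lemma \ref{volume}. Proposition \ref{ghs} now gives a very free section $\sigma$ of $S'\to\bP^1$ with
\begin{equation}\label{Msigma}
M_1\cdot\sigma\leq M\cdot\sigma\lesssim1+\theta.
\end{equation}

Next we bound the bidegree $(u,v)$ of the divisor $\rho_*\Delta'$. On the general fibre we have
\begin{equation}\label{vbound}
v=\Delta'\cdot M_1^{r-1}\cdot G=\Theta|_G\cdot(-mK_G)^{r-1}\leq d.
\end{equation}
For $u=\Delta'\cdot M_1^r$ we compare with a volume, as in \cite[\S3]{HMX}. Put
$$N:=K_{S'}+\Delta'+(2r+2)H.$$
We have $K_{S'}=\rho^*K_P+\Ram(\rho)$, and $K_P+\cO(2r+2,2r+2)$ is ample. Therefore
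$$u\leq\Delta'\cdot H^r\leq N\cdot H^r.$$
Since $\rho$ is generically finite, $(S',\Delta')$ has a minimal model over $P$ by \cite{BCHM}. Let $N''$ be the direct image of $N$ on this model. A negative extremal ray of the model is not contracted over $P$, and it has length at most $2r+2$. Hence $N''$ is nef. The contracted divisors are $\rho$-exceptional, so that
$$N\cdot H^r=N''\cdot H^r\leq(N''+H)^{r+1}=\vol(N+H).$$
The direct image of $K_{S'}+\Delta'$ on $T$ is $K_T+\Theta\sim_\bQ(\theta-2)G$. Lemma \ref{volume} thus gives $\vol(N+H)\lesssim1+\theta$, and so
\begin{equation}\label{ubound}
u\lesssim1+\theta.
\end{equation}

Every $\rho$-exceptional prime divisor occurs in $\Ram(\rho)$, and the coefficients of $\Delta'$ are less than one. Consequently
$$\Delta'\leq\rho^*\rho_*\Delta'+\Ram(\rho)=\rho^*(\rho_*\Delta'-K_P)+K_{S'}.$$
We intersect with $\sigma$ and use $K_{S'}\cdot\sigma<0$. By \eqref{Msigma}, \eqref{vbound} and \eqref{ubound},
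$$\Delta'\cdot\sigma\leq(u+2)+(v+r+1)\,M_1\cdot\sigma\lesssim1+\theta.$$
Finally, the image in $S$ of a general deformation of $\sigma$ is very free. It has degree at least $-2$ on $K_S+\Delta$, by (ii) and (iii). We conclude by \eqref{descent}.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Admissible classes}

We isolate the property of the section of Proposition \ref{reduction} which passes to the successive bases of the tower. Here $W\to B$ is a fibration from a projective manifold of dimension at least two to a curve.

\begin{defn}
A movable class $\alpha$ on $W$ is admissible if
$$f^*K_{Y/B}\cdot\pi^*\alpha\leq-1$$
for every modification $\pi:W'\to W$ and every fibration $f:W'\to Y$ over $B$, where $Y$ is a manifold of dimension at least two.
\end{defn}

In particular, $K_{W/B}\cdot\alpha\leq-1$.

\begin{lemma}\label{adm}
{\rm (1)} If $s$ is a section with $\mu:=\mu_{\min}(N_s)>0$, then $[s]/\mu$ is admissible.

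{\rm (2)} Let $\alpha$ be admissible and let $\pi,f$ be as in the definition. Assume that no prime divisor of $W$ is sent by $W\dashrightarrow Y$ to a subset of codimension at least two. Then $\beta:=f_*\pi^*\alpha$ is admissible on $Y$.
\end{lemma}

\begin{proof}
(1) Let $W^\circ\supset s$ be the open set on which $W\to B$ is smooth, and let $A$ be a divisor on $W$. Assume that $\Omega^q_{W/B}(A)$ has a non-zero section on $W^\circ$. Its leading term along $s$ is a non-zero section of $\Sym^jN_s^*\otimes\wedge^qN_s^*\otimes\cO(A)|_s$, for some $j\geq0$. Hence $A\cdot s\geq q\mu$. The case $q=0$ shows that $[s]$ is movable.

Now let $q:=\dim Y-1$ and $A:=-\pi_*f^*K_{Y/B}$. Outside a set of codimension two in $W^\circ$, the map $\pi$ is an isomorphism, and $f\pi^{-1}$ takes its values in the smooth locus of $Y\to B$. There, the inverse image of relative $q$-forms gives a non-zero section of $\Omega^q_{W/B}(A)$. It extends to $W^\circ$, so that $A\cdot s\geq q\mu\geq\mu$.

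(2) The class $\beta$ is movable. Let $Y'\to Y$ be a modification, let $W''\to W'$ be a modification which maps to $Y'$, and let $\beta'$ be the direct image on $Y'$ of the inverse image of $\alpha$. The inverse image in $W''$ of a divisor contracted by $Y'\to Y$ is exceptional over $W$, by assumption. So $\beta'$ vanishes on such divisors, and it is the inverse image of $\beta$. The inequalities required of $\beta$ are now among those satisfied by $\alpha$.
\end{proof}

\subsection{The inductive statement}

We recall the canonical bundle formula. Let $(V,\Delta)$ be a projective klt pair, and let $f:V\to Y$ be a fibration such that $K_V+\Delta\sim_\bQ0$ over $Y$. Then
$$K_V+\Delta\sim_\bQ f^*(K_Y+\Phi+M),$$
where the discriminant $\Phi$ is effective. The moduli part $M$ is the trace of a b-divisor, which depends only on the crepant class of the generic fibre. This b-divisor descends to a nef divisor on every sufficiently high model of $Y$, see \cite{Am}. We need moreover the following case of Shokurov's conjecture.

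\begin{theorem}[{\cite[Theorem 1.1]{B2}}]\label{shok}
Given $r$ and $\ep$, there is $\delta>0$ with the following property. If, in the situation above, $(V,\Delta)$ is $\ep$-lc, $\dim V-\dim Y\leq r$ and $-K_V$ is big over $Y$, then the coefficients of $\Phi$ are at most $1-\delta$.
\end{theorem}

Theorem \ref{main} is a consequence of the next result.

\begin{theorem}\label{induction}
For all $r\geq1$ and $\ep$ there is a constant $C(r,\ep)$ with the following property. Let $(W,\Delta)$ be an $\ep$-pair with $\Delta$ big. Let $W\to B$ be a fibration onto a curve, whose general fibre $F$ is rationally connected of dimension $r$. Assume that $K_W+\Delta$ is pseudo-effective over $B$, and let $\alpha$ be an admissible class. Then
$$D:=(K_{W/B}+\Delta)\cdot\alpha\geq0,$$
and $F$ contains a very free curve $\Gamma$ such that $\Delta\cdot\Gamma\leq C(r,\ep)\,(1+D)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
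Take $c$, $W\to B$, $L_W$ and $s$ as in Proposition \ref{reduction}. The class $\alpha_W:=[s]/\mu_{\min}(N_s)$ is admissible, and $L_W\cdot\alpha_W<c$. Choose $k>0$ such that $K_W+kL_W$ is ample, and a $\frac12$-pair $(W,\Delta)$ with $\Delta\sim_\bQ kL_W$. Since $K_{W/B}\cdot\alpha_W\leq-1$, we have $1+D\leq kc$. Theorem \ref{induction} gives a very free curve $\Gamma$ with
$$L\cdot\Gamma\leq C(r,\tfrac12)\,c$$
in a smooth fibre of $X\to Z$. It deforms to the general fibre. By \S\ref{conv}, we can take $C(r)=C(r,\frac12)$.
\end{proof}

\subsection{Proof of Theorem \ref{induction}}

We argue by induction on $r$, for all $\ep$ at once. We use the results of \cite{BCHM} for klt pairs with big boundary: non-vanishing, the existence of good minimal models and of ample models, and the rationality of pseudo-effective thresholds.
\smallskip

\noindent\emph{Step 1. Passing to the threshold.}

Let $t$ be the least number such that $K_W+t\Delta$ is pseudo-effective over $B$. It is rational, and $0<t\leq1$ because $F$ is uniruled. Put $D_t:=(K_{W/B}+t\Delta)\cdot\alpha$. Then
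$$D=\frac{D_t}t-\Big(\frac1t-1\Big)K_{W/B}\cdot\alpha,\qquad\hbox{so that}\qquad1+D\geq\frac{1+D_t}t.$$
The statement for $t\Delta$ thus implies the statement for $\Delta$. We may therefore assume that $K_W+\Delta$ is not big over $B$.
\smallskip

\noindent\emph{Step 2. Construction of a Fano fibration.}

Let $(W_0,\Delta_0)$ be a good minimal model of $(W,\Delta)$ over $B$, and let $W_0\to Y_0$ be the fibration onto the ample model. By Step 1, $\dim Y_0\leq r$. Let $\Phi_0$ be the discriminant. We choose a resolution $Y\to Y_0$ such that:
\begin{enumerate}
\item[(a)] the moduli b-divisor descends to a nef divisor $M$ on $Y$;
\item[(b)] the exceptional locus of $Y\to Y_0$, together with the strict transform of $\Phi_0$, is a divisor with simple normal crossings;
\item[(c)] no prime divisor of $W$ is sent to a subset of codimension at least two in $Y$.
\end{enumerate}
Property (c) is obtained by flattening, and it persists on higher models.

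Let $\pi:W'\to W$ be a log resolution which maps to $W_0$ and to $Y$. Let $f:W'\to Y$ be the induced fibration, and let $\Delta'$ be the transform of $\Delta$. Take a good minimal model of $(W',\Delta')$ over $Y$. Its ample model $Y_1\to Y$ is birational, because $K_{W'}+\Delta'$ has Kodaira dimension zero on the general fibre of $f$, by Lemma \ref{transform}. On this minimal model the boundary is big over $Y_1$, and a small multiple of it is equivalent over $Y_1$ to a klt adjoint divisor. We pass to the ample model of the boundary over $Y_1$.

The result is a birational contraction $\nu:W'\dashrightarrow W_1$ and a fibration $f_1:W_1\to Y_1$. After replacing $(W',\Delta')$ by a further transform, $\nu$ is a morphism. The divisor $\Delta_1:=\nu_*\Delta'$ is $\bQ$-Cartier and $f_1$-ample, and
\begin{equation}\label{model}
K_{W'}+\Delta'\geq\nu^*(K_{W_1}+\Delta_1),\qquad K_{W_1}+\Delta_1\sim_\bQ f_1^*(K_{Y_1}+\Phi_1+M_1).
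\end{equation}
In particular, $(W_1,\Delta_1)$ is $\ep$-lc.

Over the open set where $Y\to Y_0$ is an isomorphism, both $W_0$ and $W_1$ are weak log canonical models of $(W',\Delta')$. By the negativity lemma, they are crepant to each other over this set. Hence the two discriminants agree there, and $M_1$ is the inverse image of $M$. Let $\Phi$ be the direct image of $\Phi_1$ on $Y$. By (b) and Theorem \ref{shok}, $(Y,\Phi)$ is a $\delta$-pair, where $\delta\leq1/2$ depends only on $r$ and $\ep$.

Let $Y^\circ\subset Y$ be the open set over which $Y_1\to Y$ is an isomorphism. Its complement has codimension at least two. By \eqref{model},
$$K_{W'}+\Delta'\sim_\bQ f^*(K_Y+\Phi+M)+R,$$
where $R$ is effective over $Y^\circ$. The components of $R$ lying over $Y\setminus Y^\circ$ are $\pi$-exceptional, by (c). Thus $R\cdot\pi^*\alpha\geq0$, and the movable class $\beta:=f_*\pi^*\alpha$ satisfies
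\begin{equation}\label{base}
(K_{Y/B}+\Phi+M)\cdot\beta\leq(K_{W'/B}+\Delta')\cdot\pi^*\alpha=D.
\end{equation}
Moreover $K_Y+\Phi+M$ is pseudo-effective over $B$. Indeed, $K_{W_1}+\Delta_1$ is, and so is $K_{Y_1}+\Phi_1+M_1$.

For $b\in B$ general, let $F'$, $F_1$ and $Y_b$ be the fibres of $W'$, $W_1$ and $Y$. Since $(K_W+\Delta)|_F$ is pseudo-effective, \eqref{descent} reduces us to finding a very free curve $\Gamma'$ in $F'$ with
\begin{equation}\label{goal}
\Delta'\cdot\Gamma'\leq C\,(1+D),
\end{equation}
where $C$ depends only on $r$ and $\ep$.
\smallskip

\noindent\emph{Step 3. The case $\dim Y=1$.}

Here $Y=B$, and \eqref{base} gives $D\geq0$. We apply Proposition \ref{key} to $S=F'\times\bP^1$ and $T=F_1\times\bP^1$, with $\theta=0$. The section obtained is the graph of a very free curve satisfying \eqref{goal}. This settles in particular the case $r=1$.
\smallskip

\noindent\emph{Step 4. The case $\dim Y\geq2$.}

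The class $\beta$ is admissible by (c) and Lemma \ref{adm}, and $Y_b$ is rationally connected of dimension less than $r$. Given $\eta>0$, let $A$ be an ample $\bQ$-divisor on $Y$ with $A\cdot\beta\leq\eta$. Since $M+A$ is ample, there is a $\delta$-pair $(Y,\Delta_Y)$ with $\Delta_Y\sim_\bQ\Phi+M+A$. The induction hypothesis applies to this pair. Together with \eqref{base}, it gives
$$0\leq(K_{Y/B}+\Delta_Y)\cdot\beta\leq D+\eta.$$
As $\eta$ is arbitrary, $D\geq0$. Taking $\eta=1$, we also get a very free curve $\Gamma_Y:\bP^1\to Y_b$ such that
\begin{equation}\label{theta}
0\leq\theta:=(\Phi+M)\cdot\Gamma_Y\leq\Delta_Y\cdot\Gamma_Y\leq C(\dim Y_b,\delta)\,(2+D).
\end{equation}

We replace $\Gamma_Y$ by a general deformation, so that it lies in $Y^\circ$, and we put
$$S:=F'\times_{Y_b}\bP^1,\qquad T:=F_1\times_{Y_b}\bP^1.$$
The evaluation map $\bP^1\times\Hom(\bP^1,Y_b)\to Y_b$ is smooth along $\bP^1\times\{\Gamma_Y\}$. So $S$ and $T$ are obtained from $F'$ and $F_1$ by a smooth base change, followed by restriction to a general fibre. It follows that $(S,\Delta'|_S)$ is an $\ep$-pair and that $T$ is normal. It also follows that $K_{S/\bP^1}$ and $K_{T/\bP^1}$ are the inverse images of $K_{W'/Y}$ and $K_{W_1/Y}$. By \eqref{model}, the hypotheses of Proposition \ref{key} hold, with the number $\theta$ of \eqref{theta}.

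We obtain a section $\sigma$ of $S\to\bP^1$ with ample normal bundle. Its image $\Gamma'$ in $F'$ satisfies \eqref{goal}, by \eqref{theta}. The maps $F'\to Y_b$ and $\Gamma_Y$ are transverse, and $\Gamma_Y=f\circ\Gamma'$. Hence $F'\to Y_b$ is smooth along $\Gamma'$, and there is an exact sequence
$$0\to N_\sigma\to\Gamma'^*T_{F'}\to\Gamma_Y^*T_{Y_b}\to0.$$
Both ends are ample, so $\Gamma'$ is very free. This finishes the proof.\qed

\section{Growth of the constant}

We prove Theorem \ref{lower}. The examples are resolutions of quotients of projective space by finite abelian groups. They are built from minimal vectors of the Barnes--Wall lattices \cite{BW}, which form nearly orthogonal bases of Kerdock type \cite{CCKS}. We include a proof of the classical facts that we need.

\subsection{A lattice with nearly orthogonal minimal vectors}

Let $s=2^l$ with $l\geq1$, and let $\mathbb F$ be the field with $s$ elements. In the Euclidean space $\bR^{\mathbb F\times\mathbb F}$, of dimension $s^2$, consider the $2s^3$ unit vectors
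$$(x,y)\mapsto\pm\,s^{-1}(-1)^{\Tr(axy+bx+cy)},\qquad a,b,c\in\mathbb F.$$
We denote them by $(u_j)_{j\in J}$, and we let $\Lambda$ be the lattice which they generate.

\begin{lemma}\label{lattice}
The $u_j$ form $2s$ orthonormal bases, and $\sum u_j=0$. For $j\neq j'$ we have $\langle u_j,u_{j'}\rangle\leq1/s$. Every non-zero vector of $\Lambda$ has length at least one.
\end{lemma}

\begin{proof}
Fixing $a$ and the sign gives an orthonormal basis. For different values of $a$ the scalar product is $\pm1/s$, as one sees by summing over $x$ first.

For the last claim, identify $\mathbb F\times\mathbb F$ with $\{0,1\}^{2l}$, with coordinates $z_i$. Each $su_j$ is, up to sign, a product of factors $1-2z_i$ and $1-2z_iz_k$. Hence every $P\in s\Lambda$ is a multilinear polynomial, in which the coefficient of a monomial of degree $e$ is divisible by $2^{\lceil e/2\rceil}$. Let $P\neq0$, and let $2^k$ be the largest power of $2$ dividing all its coefficients. Modulo $2$, the polynomial $P/2^k$ is non-zero of degree at most $2k$. It is therefore odd at no fewer than $2^{2l-2k}$ points, and $\|P\|^2\geq2^{2l}=s^2$.
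\end{proof}

\subsection{The toric manifolds}

Put $N_\bR:=\bR^J/\bR(1,\dots,1)$, of dimension $r=2s^3-1$. Let $e_j$ be the images of the basis vectors, and let $\partial:N_\bR\to\bR^{\mathbb F\times\mathbb F}$ be the surjection given by $\partial e_j=u_j$. Fix a basis $(w_i)$ of the lattice $\ker\partial\cap\sum\bZ e_j$. For a large integer $q$, let $N$ be the lattice generated by the $e_j$ and the $w_i/q$. Then $\partial N=\Lambda$, and all these generators are primitive.

The function
$$h(x):=\frac1{|J|}\sum_jx_j-\min_jx_j$$
is well defined and convex on $N_\bR$. Choose a smooth projective fan for $N$, on whose cones $h$ is linear, and which contains the rays through the $e_j$ and the $\pm w_i$. Let $X$ be the corresponding toric manifold, and denote by $D_v$ the invariant divisor attached to a primitive ray generator $v$. The $\bQ$-divisor $L:=\sum h(v)D_v$ is nef.

A curve class is a family of numbers $a_v=\alpha\cdot D_v$ with $\sum a_vv=0$, and it is movable if all $a_v\geq0$. We define $\alpha$ by
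$$a_v=\frac1{2s}\ \hbox{ for }v=e_j,\qquad a_v=1\ \hbox{ for }v=\pm w_i/q,\qquad a_v=0\ \hbox{ otherwise}.$$
Then $L\cdot\alpha=1/(2s)+O(1/q)$. We take $q$ so large that $0<L\cdot\alpha\leq1/s$.

Let us check that $\mu_{\alpha,\min}(T_X)\geq1$. The Harder--Narasimhan filtration is invariant under the torus. An invariant saturated subsheaf of $T_X$ is generated, on the torus, by a subspace $V\subset N\otimes\bC$. The quotient has rank $\codim V$ and degree $\sum_{v\notin V}a_v$. Each of the $2s$ bases of Lemma \ref{lattice} has at least $\codim\partial V$ vectors outside $\partial V$. So the $e_j$ contribute at least $\codim\partial V$ to this degree. The $w_i/q$ contribute at least the codimension of $V\cap\ker\partial$ in $\ker\partial$. These two codimensions add up to $\codim V$, as required.

Now let $\Gamma$ be an irreducible curve through two very general points, and put $n_v:=D_v\cdot\Gamma\in\bN$. No non-trivial character is constant on $\Gamma$, so the vectors $v$ with $n_v>0$ span $N_\bR$. Let $x(v)\in\bR^J$ be the representative of $v$ whose least coordinate is zero. Since $\sum n_vv=0$, we have
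$$\sum_vn_v\,x(v)=(t,\dots,t),\qquad\hbox{where }t=L\cdot\Gamma.$$
At least $s^2$ of the vectors with $n_v>0$ satisfy $\partial v\neq0$. For one of them, $x=x(v)$ therefore satisfies
$$0\leq x_j\leq t,\qquad\sum_jx_j\leq\frac{t\,|J|}{s^2}=2st.$$
By Lemma \ref{lattice},
$$1\leq\Big\|\sum_jx_ju_j\Big\|^2\leq\sum_jx_j^2+\frac1s\Big(\sum_jx_j\Big)^2\leq6st^2.$$
Hence $L\cdot\Gamma\geq\sqrt{s/6}\;L\cdot\alpha\geq\frac13r^{1/6}L\cdot\alpha$, and Theorem \ref{lower} is proved.\qed

\section{Slopes, cotangent tensors and Fano varieties}

\subsection{The least connecting degree}

Let $\cF$ be an algebraic foliation of rank $r$ on $X$ with rationally connected general leaf, and let $L$ be a nef $\bQ$-divisor. Denote by $d(\cF,L)$ the least $L$-degree of a very free curve in the general leaf. Put
$$\lambda(\cF,L):=\inf\frac{L\cdot\alpha}{\mu_{\alpha,\min}(\cF)},$$
where $\alpha$ runs over the movable classes with $\mu_{\alpha,\min}(\cF)>0$ on all modifications of $X$.

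\begin{corollary}\label{twosided}
We have $\lambda(\cF,L)\leq d(\cF,L)\leq C(r)\,\lambda(\cF,L)$.
\end{corollary}

\begin{proof}
The second inequality is Theorem \ref{main}. For the first, let $\Gamma$ be very free in a general fibre of $f:X\to Z$. It is free in $X$, so its class $\alpha$ is movable. A torsion-free quotient of $\cF$ is locally free along a general deformation of $\Gamma$, and its restriction is ample. Hence $\mu_{\alpha,\min}(\cF)\geq1$.
\end{proof}

By \cite{CDP}, a projective manifold is rationally connected if and only if $(\Omega^1_X)^{\otimes m}\otimes L^k$ has no sections for $L$ ample and $m/k$ large. We can now locate the threshold, up to a factor depending only on the dimension.

\begin{corollary}
Let $X$ be a rationally connected projective manifold of dimension $n$, let $L$ be an ample line bundle, and put $d:=d(T_X,L)$. Then
$$\frac d{C(n)}\leq\sup\Big\{\frac mk:\ m,k\geq1,\ H^0\big(X,(\Omega^1_X)^{\otimes m}\otimes L^k\big)\neq0\Big\}\leq d.$$
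\end{corollary}

\begin{proof}
The upper bound follows by restriction to very free curves. Let $0<t<d/C(n)$ be rational. By Theorem \ref{main}, every non-zero movable class satisfies $\mu_{\alpha,\min}(T_X)<L\cdot\alpha/t$. So there is a saturated subsheaf $\cS\subset\Omega^1_X$, of some rank $q>0$, such that
$$\big(c_1(\cS)/q+L/t\big)\cdot\alpha>0.$$
By the Hahn--Banach theorem, the convex hull of the classes $c_1(\cS)/q+L/t$ meets the big cone. Thus some rational convex combination $\sum c_i\,c_1(\cS_i)/q_i+L/t$ is big. For $m$ large and divisible, the line bundle $\bigotimes_i(\det\cS_i)^{mc_i/q_i}\otimes L^{m/t}$ has a non-zero section. This bundle embeds in $(\Omega^1_X)^{\otimes m}\otimes L^{m/t}$.
\end{proof}

\subsection{Singular Fano varieties}

\begin{corollary}
Let $X$ be a normal projective variety of dimension $n$ such that $-K_X$ is $\bQ$-Cartier and ample. Assume that $T_X$ is slope semistable with respect to $-K_X$. Then two general points of $X$ lie on an irreducible rational curve $\Gamma$ with
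$$-K_X\cdot\Gamma\leq n\,C(n).$$
Moreover, any two points are joined by a chain of rational curves of anticanonical degree at most $2n$, and $(-K_X)^n\leq(n+1)^n$.
\end{corollary}

\begin{proof}
Let $\pi:X'\to X$ be a resolution, and put $L:=-\pi^*K_X$ and $\alpha:=L^{n-1}$. The class $\alpha$ vanishes on exceptional divisors. So $T_{X'}$ is $\alpha$-semistable, of slope $L\cdot\alpha/n$, and Theorems \ref{main} and \ref{sharp} apply.
\end{proof}

The hypothesis holds for K\"ahler--Einstein klt Fano varieties \cite{DGP}. These do not form a bounded family, but the estimates are independent of their singularities. For smooth $X$, the volume bound is contained in \cite{LZ}.

\end{document}
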